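\documentclass[12pt,a4paper,parskip=half,abstracton]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bM}{\mathbb M}
\newcommand{\bI}{\mathbb I}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\fin}{\hspace*{\fill}$\square$}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}

\title{Homology classes of groups that no\\ Fredholm representation detects}
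\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely presented group $\Gamma$ for which Kasparov's coassembly map
\[
KK_0(C^*_{\max}(\Gamma),\C)\longrightarrow K^0(B\Gamma)
\]
is not rationally surjective, even after restriction to a finite subcomplex. More precisely, there is a class in $K_0(B\Gamma)$ which pairs to $1$ with a line bundle and to $0$ with every Fredholm representation of $\Gamma$, with coefficients in any separable exact $C^*$-algebra. Thus Fredholm representations and their families do not reach all higher signatures.

The main ingredient is an infinite Kazhdan group for which the index of every Fredholm representation is carried by the invariant vectors. The same analytic argument shows that a group containing an expander has no $\gamma$-element.
\end{abstract}

\tableofcontents

\section{Overview}

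Let $\Gamma$ be a countable discrete group. We write $C^*(\Gamma)$ for its maximal and $C^*_r(\Gamma)$ for its reduced $C^*$-algebra. A finite-dimensional unitary representation of $\Gamma$ gives a flat bundle on $B\Gamma$, whose rational Chern classes vanish. One of the main approaches to the Novikov conjecture is to enlarge the notion of representation until all rational cohomology classes of $B\Gamma$ are reached.

Lusztig used families of representations for this purpose \cite{lusztig}. Mishchenko used \emph{Fredholm representations} \cite{mishchenko}. These are pairs of unitary representations together with a Fredholm operator which intertwines them modulo compact operators. Their homotopy classes form the group $KK_0(C^*(\Gamma),\C)$, and their index bundles define Kasparov's coassembly map \cite{kasparov}
\begin{equation}\label{eq:coassembly}
\mu_\Gamma^*:KK_0(C^*(\Gamma),\C)\longrightarrow K^0(B\Gamma)
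\end{equation}
to representable $K$-theory. It is dual to the maximal assembly map $\mu_\Gamma:K_*(B\Gamma)\to K_*(C^*(\Gamma))$, in the sense that
\begin{equation}\label{eq:duality}
\langle\mu_\Gamma^*(x),y\rangle=x_*\mu_\Gamma(y).
\end{equation}

Coassembly also underlies the recent computations of groups of quasi-representations by Willett \cite{willett} and Bunke \cite{bunke}. Both first identify quasi-representations with a form of the $K$-homology of $C^*(\Gamma)$. They then use that \eqref{eq:coassembly} is an isomorphism for torsion-free groups with the Haagerup property \cite{higson-kasparov}. For infinite Kazhdan groups it is known not to be an isomorphism. The applications to topology, however, only need its image to be large, and this is the case whenever $\Gamma$ has a $\gamma$-element. The present paper shows that it is not the case in general.

We allow coefficient algebras, so that families and rational coefficients are included.

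\begin{defn}\label{def:invisible}
A class $y$ in $K_*(B\Gamma)$ is \emph{invisible} if $x_*\mu_\Gamma(y)=0$ in $K_*(D)$ for every separable exact $C^*$-algebra $D$ and every $x$ in $KK_0(C^*(\Gamma),D)$.
\end{defn}

The choice $D=\C$ gives Fredholm representations, $D=C(Y)$ gives families of them, and the universal UHF algebra gives rational coefficients. Suspensions of $D$ account for odd Kasparov classes. If $\Gamma$ has a $\gamma$-element, for example if it embeds coarsely in a Hilbert space, then every invisible class is torsion; see \cite{kasparov,tu} and the discussion in \cite{dadarlat}. To our knowledge, no invisible class of infinite order was known.

\begin{maintheorem}\label{thm:A}
There are a finitely presented group $\Gamma$, a class $y$ in $K_0(B\Gamma)$ with $\ch(y)\in H_2(B\Gamma;\Q)$, and a complex line bundle $\mathcal L$ on $B\Gamma$ such that
\[
\langle[\mathcal L],y\rangle=1\qquad\text{and}\qquad y\text{ is invisible}.
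\]
Such $y$ and $\mathcal L$ also exist for a finitely generated group with a four-dimensional classifying space.
\end{maintheorem}

The proof is given in Section~\ref{sec:class}. Degree two is the lowest possible. Indeed, the trivial representation detects degree zero, and rational classes of degree one survive in the abelianization.

Let $\Gamma$ and $\mathcal L$ be as in Theorem~\ref{thm:A}.

\begin{cor}\label{cor:coassembly}
There is a finite subcomplex $Y$ of $B\Gamma$ such that no nonzero multiple of $[\mathcal L|_Y]$ is the restriction of a class in the image of $\mu^*_\Gamma$. In particular, Kasparov's coassembly map is not rationally surjective.
\end{cor}

\begin{proof}
Choose $Y$ so that $y$ comes from $K_0(Y)$, and use \eqref{eq:duality}.
\end{proof}

Theorem~\ref{thm:A} is not a counterexample to the strong Novikov conjecture. By a theorem of Hanke and Schick \cite{hanke-schick}, the class $\mu_\Gamma(y)$ has infinite order whenever $\ch(y)$ pairs nontrivially with the subring of $H^*(B\Gamma;\Q)$ generated in degrees at most two. So our higher index is nonzero, but no Fredholm representation extracts a nonzero number from it. Taking $D=C^*(\Gamma)$ shows that exactness cannot be dropped from Definition~\ref{def:invisible}. The following geometric form of the result is proved in Section~\ref{sec:fp}.

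\begin{cor}\label{cor:manifolds}
For every $n\ge4$ there is a closed connected spin $n$-manifold $M$, with fundamental group $\pi$, which has the following properties.
\begin{enumerate}
\item The fundamental class has nonzero image in $H_n(B\pi;\Q)$, and the index of the Dirac operator in $K_n(C^*(\pi))$ has infinite order.
\item The class of the Dirac operator in $K_n(B\pi)$ is invisible.
\end{enumerate}
\end{cor}

We deduce Theorem~\ref{thm:A} from a statement about a single Kazhdan group. For a group $N$ with property (T), let $p$ in $C^*(N)$ denote the Kazhdan projection. It acts in every unitary representation as the projection onto the invariant vectors.

\begin{maintheorem}\label{thm:B}
There is an infinite two-generated group $N$ with property~\textup{(T)} such that
\[
x_*\bigl([1-p]\otimes\zeta\bigr)=0\quad\text{in }K_*(D)
\]
for all separable unital $B$, all separable exact $D$, all $\zeta$ in $K_*(B)$, and all $x$ in $KK_0(C^*(N)\otimes_{\max}B,D)$.
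\end{maintheorem}

The group is constructed in Section~\ref{sec:group}. For $B=D=\C$, the theorem says that the index of every Fredholm representation of $N$ equals its index on the invariant vectors. The group $N$ receives Lipschitz maps from an expander, as do Gromov's groups \cite{gromov}. We arrange in addition that the images of the graphs equidistribute in every unitary representation. The ghost projections of Higson, Lafforgue and Skandalis \cite{hls} then give information about the maximal algebra.

To pass to homology in positive degree, we construct $N$ as the kernel of a surjection $G\to\Z^3$, where $G$ has a two-dimensional classifying space. The fundamental class of $\Z^3$ transgresses to a class $z$ in $H_2(N)$ which dies in $G$. The fibre product
\[
\Lambda:=G\times_{\Z^3}G
\]
contains $N\times N$, and the copy of $z$ in the second factor survives in $H_2(\Lambda)$. By Theorem~\ref{thm:B}, a Fredholm representation of $\Lambda$ sees this class only through the vectors invariant under the first factor. On these vectors $\Lambda$ acts through $G$, where the class is zero.

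For the reduced algebra no equidistribution is needed, and the argument applies to every group containing an expander in the sense of Definition~\ref{def:expander}.

\begin{maintheorem}\label{thm:C}
If a countable group $G$ contains a weakly embedded expander, then $x_*[1]=0$ for every separable exact $D$ and every $x$ in $KK_0(C^*_r(G),D)$. In particular, $G$ has no $\gamma$-element.
\end{maintheorem}

This applies to the fundamental groups of the closed aspherical manifolds of Sapir \cite{sapir} and Osajda \cite{osajda}. Theorem~\ref{thm:C} is a short consequence of the method of \cite{hls}. It says nothing about Fredholm representations which are not tempered, and controlling those is the main point of Theorems~\ref{thm:A} and~\ref{thm:B}.

We do not obtain Theorem~\ref{thm:A} for a group with a finite classifying space, or for coassembly on $E$-theory. Section~\ref{sec:relations} discusses these questions and the relation to counterexamples to the Baum--Connes conjecture.

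\section{Expanders and Kasparov classes}\label{sec:analysis}

\subsection{Conventions}

The symbol $\otimes$ between $C^*$-algebras denotes the minimal tensor product. We write $\avg$ for the average over a finite set, and we regard finitely supported probability measures on a group as elements of its group algebra.

Let $C$ be any $C^*$-algebra. The functor $A\mapsto K_*(A\otimes C)$ on separable $C^*$-algebras is homotopy invariant, stable and split exact. By the universal property of $KK$-theory \cite{higson}, a class $x$ in $KK_0(A,D)$ therefore induces maps
\begin{equation}\label{eq:xC}
x_C:K_*(A\otimes C)\longrightarrow K_*(D\otimes C).
\end{equation}
They are natural in $C$, and $x_\C=x_*$.

Let $G$ be a countable group.

\begin{defn}\label{def:expander}
An \emph{expander in $G$} consists of finite connected regular graphs $X_j$ of a fixed degree, with vertex sets $V_j$, and of maps $f_j:V_j\to G$, for $j\ge1$, subject to the following conditions.
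\begin{enumerate}
\item There is $\lambda<1$ such that the Markov operator $R_j$ of simple random walk on $X_j$ has spectrum in $[-1,\lambda]\cup\{1\}$ for every $j$.
\item There is a finite subset $\Sigma$ of $G$ which contains $f_j(v)^{-1}f_j(w)$ for every $j$ and all adjacent vertices $v,w$ of $X_j$.
\end{enumerate}
The expander is \emph{weakly embedded} if $\max_{g\in G}|f_j^{-1}(g)|/|V_j|$ tends to zero.
\end{defn}

To an expander in $G$ we associate the probability measures
\begin{equation}\label{eq:mj}
m_j:=\avg_{v,w\in V_j}f_j(v)^{-1}f_j(w).
\end{equation}
They are positive contractions in $C^*(G)$.

\subsection{The vanishing lemma}

We fix an expander in $G$. Let $A$ be a separable unital $C^*$-algebra, and let $u:G\to U(A)$ be a group homomorphism. Let $\rho:B\to A$ be a possibly nonunital homomorphism of $C^*$-algebras whose image commutes with $u(G)$. For a bounded linear functional $\phi$ on $A$ we consider the condition
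\begin{equation}\label{eq:mixing}
\lim_{j\to\infty}\sum_{g\in G}m_j(g)\,|\phi(\rho(b)u_g)|^2=0\qquad(\forall b\in B).
\end{equation}

\begin{lem}[Vanishing lemma]\label{lem:vanishing}
Assume that the functionals satisfying \eqref{eq:mixing} separate the points of $A$. Then the composite
\[
K_*(B)\xrightarrow{\rho_*}K_*(A)\xrightarrow{x_*}K_*(D)
\]
vanishes for every separable exact $D$ and every $x$ in $KK_0(A,D)$.
\end{lem}

\begin{proof}
Let $M_j$ be the algebra of operators on $\ell^2(V_j)$, with matrix units $e_{vw}$. We put $\bM:=\prod_jM_j$ and $\bI:=\bigoplus_jM_j$.

\emph{1. The ghost projection.}
For $g$ in $\Sigma$, let $a_{g,j}$ in $M_j$ be obtained from $R_j$ by keeping the entries $(v,w)$ with $f_j(v)^{-1}f_j(w)=g$ and replacing the others by zero. Its entries are nonnegative and its row and column sums are at most one, so it is a contraction. Thus $a_g:=(a_{g,j})_j$ belongs to $\bM$, and we can form
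\[
R:=\sum_{g\in\Sigma}u_g\otimes a_g\in A\otimes\bM.
\]
The $j$th component of $R$ is $U_j^*(1\otimes R_j)U_j$, where $U_j$ is the unitary $\sum_vu_{f_j(v)}\otimes e_{vv}$. The homomorphism $A\otimes\bM\to\prod_j(A\otimes M_j)$ is injective. Hence $R$ is self-adjoint with spectrum in $[-1,\lambda]\cup\{1\}$, and its spectral projection $P$ at $1$ belongs to $A\otimes\bM$.

Since $P$ commutes with $\rho(B)\otimes1$, we obtain a homomorphism
\[
\Theta:B\longrightarrow A\otimes\bM,\qquad \Theta(b):=(\rho(b)\otimes1)P.
\]
Let $e_j$ in $M_j$ be the rank-one projection onto the constant functions. The $j$th component of $\Theta$ is
\begin{equation}\label{eq:Thetaj}
\Theta_j(b)=U_j^*(\rho(b)\otimes e_j)U_j
=\frac1{|V_j|}\sum_{v,w}\rho(b)u_{f_j(v)^{-1}f_j(w)}\otimes e_{vw}.
\end{equation}
By the first equality, $\Theta_j$ induces $\rho_*$ under the identification $K_*(A\otimes M_j)\cong K_*(A)$.

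\emph{2. Vanishing at infinity.}
Let $\phi$ satisfy \eqref{eq:mixing}. We bound the operator norm by the Hilbert--Schmidt norm. The second equality in \eqref{eq:Thetaj} gives
\[
\|(\phi\otimes\id)(\Theta_j(b))\|^2\le\sum_{g\in G}m_j(g)\,|\phi(\rho(b)u_g)|^2\longrightarrow0.
\]
Thus the image $\bar\Theta(b)$ of $\Theta(b)$ in $A\otimes(\bM/\bI)$ is annihilated by $\phi\otimes\id$. For every bounded functional $\psi$ on $\bM/\bI$, the element $(\id\otimes\psi)(\bar\Theta(b))$ of $A$ is then annihilated by all these $\phi$, so it is zero. Slice maps separate the points of a minimal tensor product. We conclude that $\bar\Theta=0$.

\emph{3. Application of the Kasparov class.}
Let $\zeta$ be in $K_*(B)$, and put $\xi:=x_{\bM}\Theta_*(\zeta)$. Naturality of \eqref{eq:xC} gives the commutative diagram
\[
\xymatrix{
&K_*(A\otimes\bM)\ar[r]\ar[d]^{x_\bM}&K_*(A\otimes(\bM/\bI))\ar[d]^{x_{\bM/\bI}}\\
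K_*(D\otimes\bI)\ar[r]&K_*(D\otimes\bM)\ar[r]&K_*(D\otimes(\bM/\bI)).
}
\]
The lower row is exact because $D$ is exact. By Step~2, the class $\xi$ comes from $K_*(D\otimes\bI)\cong\bigoplus_jK_*(D)$. Its image in $K_*(D\otimes M_j)\cong K_*(D)$ therefore vanishes for all large $j$. By Step~1 and naturality, this image is $x_*\rho_*(\zeta)$ for every $j$.
\end{proof}

\subsection{The reduced algebra}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We apply Lemma~\ref{lem:vanishing} with $A=C^*_r(G)$ and the unit map $\rho:\C\to A$. The Fourier coefficients separate the points of $A$. For the Fourier coefficient at $g$ and $b=1$, the sum in \eqref{eq:mixing} is $m_j(g)$. This is at most $\max_h|f_j^{-1}(h)|/|V_j|$, which tends to zero. The first assertion follows.

A $\gamma$-element is a class in $KK_0^G(\C,\C)\cong KK_0(C^*(G),\C)$ which, in particular, has index one and factors through a proper $G$-$C^*$-algebra $\mathcal P$. The maximal and reduced crossed products of $\mathcal P$ agree. Descent of the two factors, followed by the trivial representation, gives a composite of Kasparov classes
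\[
C^*_r(G)\longrightarrow\mathcal P\rtimes_rG\cong\mathcal P\rtimes_{\max}G\longrightarrow C^*(G)\longrightarrow\C.
\]
Its pullback to $C^*(G)$ is $\gamma$, so it sends $[1]$ to $1$. This contradicts the first assertion.
\end{proof}

\section{A Kazhdan group with equidistributed expanders}\label{sec:group}

\subsection{Labelled graphs}

A \emph{labelling} of a graph by a set $S$ assigns to each edge an orientation and a letter in $S$. Traversing the edge backwards reads the inverse letter. The labelling is \emph{reduced} if the oriented edges starting at any given vertex have distinct labels. All paths below are non-backtracking.

For primes $q\equiv1\pmod{20}$, consider the graphs $X^{5,q}$ of Lubotzky, Phillips and Sarnak \cite{lps}. They are connected and $6$-regular, and every adjacency eigenvalue other than $6$ has absolute value at most $2\sqrt5$. Their girths tend to infinity, and their diameters are bounded by a constant multiple of their girths. We choose a recursive sequence $(X_j)_{j\ge1}$ of these graphs whose girths $g_j$ satisfy $g_1\ge48$ and $g_{j+1}\ge g_j+12$.

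We use the following case of a theorem of Osajda.

\begin{theorem}[{\cite{osajda}}]\label{thm:osajda}
There are a finite set $S$ and a recursive reduced labelling of $\bigsqcup_jX_j$ by $S$ with the following property. The label of a path in $X_j$ of length at least $g_j/12$ is not the label of any other path in $\bigsqcup_iX_i$.
\end{theorem}

The labelling is constructed one graph at a time, and each step can be carried out by exhaustive search. This gives recursiveness, as observed in \cite{osajda} in the application to aspherical manifolds. We need recursiveness only in order to obtain a finitely presented group.

We now add a random component to the labels. For each $s$ in $S$ we introduce two letters $s'$ and $s''$. Let $F$ be the free group on these letters and two further letters $a,b$. A \emph{colouring} of $X_j$ is a map $c$ from its edges to the subset $\{1,a,b\}$ of $F$. For an oriented edge $e$ with label $s$ in $S$ and reverse $\bar e$, we set
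\begin{equation}\label{eq:labels}
\begin{aligned}
\ell(e)&:=s'\,c(e)\,s'',&\qquad \ell(\bar e)&:=\ell(e)^{-1},\\
T(e)&:=\tfrac13\,s'(1+a+b)s'',& T(\bar e)&:=T(e)^*.
\end{aligned}
\end{equation}
Thus $T(e)$ is the expectation of $\ell(e)$ for a uniformly random colour. For $L\ge1$, averaging over all paths $(e_1,\dots,e_L)$ in $X_j$ gives two probability measures on $F$:
\begin{equation}\label{eq:nu}
\nu_{j,L}:=\avg\ \ell(e_1)\cdots\ell(e_L),\qquad
\bar\nu_{j,L}:=\avg\ T(e_1)\cdots T(e_L).
\end{equation}
Only the first depends on the colouring.

\begin{lem}\label{lem:colouring}
There is a recursive sequence of colourings of the graphs $X_j$ such that
\[
\lim_{j\to\infty}\|\nu_{j,L}-\bar\nu_{j,L}\|_{\ell^1(F)}=0\qquad(\forall L\ge1).
\]
\end{lem}

\begin{proof}
First colour the edges independently and uniformly. Fix $L$, and let $j$ be so large that $g_j>L$. A path of length $L$ then has distinct edges, so $\bar\nu_{j,L}$ is the expectation of $\nu_{j,L}$.

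Each coefficient of $\nu_{j,L}$ is an average of indicator variables, one for each path. Variables belonging to paths without a common edge are independent. A given path shares an edge with a number of paths bounded in terms of $L$. Hence the variance of each coefficient is $O(1/|V_j|)$. The supports lie in a finite set depending only on $L$, so the expectation of $\|\nu_{j,L}-\bar\nu_{j,L}\|_1$ tends to zero.

These norms are at most $2$. Therefore the expectation of
\[
\sum_{L=1}^j2^{-L}\|\nu_{j,L}-\bar\nu_{j,L}\|_1
\]
also tends to zero. For each $j$ we choose the lexicographically first colouring which minimizes this sum.
\end{proof}

We fix these colourings. Let $X_j'$ be obtained from $X_j$ by replacing every edge $e$ by a path of length two or three with label $\ell(e)$.

\subsection{The presentation}

Let $\Omega$ be a graph with a reduced labelling. The group defined by $\Omega$ has the letters as generators and the labels of closed paths as relators. A \emph{piece} is a path whose label is also the label of a different path in $\Omega$. The graph satisfies $C'(1/6)$ if every piece contained in a simple closed path has less than one sixth of the length of that closed path.

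We use the basic theorem of graphical small cancellation theory. It is due to Gromov \cite{gromov} and Ollivier \cite{ollivier}, and to Gruber \cite{gruber} for infinitely many components.

\begin{theorem}\label{thm:smallcancellation}
Assume that $\Omega$ satisfies $C'(1/6)$.
\begin{enumerate}
\item The presentation complex obtained by choosing a free basis of the fundamental group of each component of $\Omega$ is aspherical.
\item Every nonempty reduced word representing the identity contains more than half of the label of a simple closed path in $\Omega$.
\end{enumerate}
\end{theorem}

We apply this to a version of the Rips construction \cite{rips}. Ollivier and Wise \cite{ollivier-wise} combined that construction with a labelled expander graph in order to obtain a kernel with property~(T). The use of high powers to rule out finite quotients follows Pride \cite{pride}.

We introduce three more letters $t_1,t_2,t_3$. Let $(u_k)_{k\ge1}$ run periodically through the finite list of words
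\begin{equation}\label{eq:list}
s',\ s''\quad(s\in S),\qquad
t_i^{\pm1}a\,t_i^{\mp1},\ t_i^{\pm1}b\,t_i^{\mp1},\qquad
[t_i,t_{i'}]\quad(i<i').
\end{equation}
Put $n_k:=1000^k\,k!$ and
\begin{equation}\label{eq:relators}
w_k:=\prod_{l=101}^{200}a^{l\,n_k}b^{n_k},\qquad r_k:=u_kw_k.
\end{equation}
Let $\Omega$ be the disjoint union of the graphs $X_j'$ and of cycles labelled by the words $r_k$.

\begin{lem}\label{lem:C6}
The labelling of $\Omega$ is reduced and satisfies $C'(1/6)$.
\end{lem}

\begin{proof}
The words $r_k$ are cyclically reduced. The labelling of $X'_j$ is reduced at the old vertices because that of $X_j$ is, and at the new vertices by \eqref{eq:labels}. No path in $X'_j$ reads a letter $t_i^{\pm1}$ or two consecutive letters from $\{a^{\pm1},b^{\pm1}\}$.

Consider a piece on the cycle $r_k$. The exponents $l\,n_k$ are pairwise distinct as $l$ and $k$ vary. For $102\le l\le200$, the word $b\,a^{l n_k}b$ is thus read on exactly one path in $\Omega$. The piece contains none of these words or their inverses. Its length is therefore at most
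\[
(200+1+101+1+102)\,n_k+4.
\]
This is less than one sixth of $|w_k|=15150\,n_k$.

Now consider a piece of length $m$ in $X'_j$. If its label also occurs on a cycle $r_k$, then $m\le3$ by the first paragraph. Otherwise it occurs on a second path in $\bigsqcup_iX'_i$. The piece contains at least $(m-4)/3$ complete subdivided edges. These are recognized from the label, so they correspond to complete subdivided edges of the second path.

If there is at least one such edge, we obtain two paths in $\bigsqcup_iX_i$ with the same label. They are distinct, since in a reduced labelling a path is determined by its label and any one of its vertices. Theorem~\ref{thm:osajda} gives $(m-4)/3<g_j/12$. In all cases,
\[
m<g_j/4+4\le g_j/3.
\]
The girth of $X'_j$ is at least $2g_j$, which proves the assertion.
\end{proof}

\begin{defn}\label{def:G}
We let $G$ be the group defined by $\Omega$, and $N$ its subgroup generated by $a$ and $b$.
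\end{defn}

\begin{prop}\label{prop:G}\mbox{}
\begin{enumerate}
\item The group $G$ has a recursive aspherical presentation and solvable word problem. In particular, $BG$ and $BN$ have two-dimensional models.
\item The group $N$ contains all $s'$ and $s''$, and there is an exact sequence
\[
1\longrightarrow N\longrightarrow G\xrightarrow{\ \varphi\ }\Z^3\longrightarrow1.
\]
\item The group $N$ is infinite and perfect, and all its finite-dimensional unitary representations are trivial.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{1.} We apply Theorem~\ref{thm:smallcancellation}. The graph $\Omega$ is recursive. Only finitely many of its components have girth below a given bound, and they can be listed effectively. Thus Dehn's algorithm solves the word problem.

\emph{2.} By \eqref{eq:relators}, every word in \eqref{eq:list} represents an element of $N$. Hence $N$ is normal. Setting $a=b=1$ in the presentation leaves the standard presentation of $\Z^3$.

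\emph{3.} Let $\chi$ be a homomorphism from $N$ to a finite group. The order of that group divides $n_k$ for all large $k$, and then $\chi(w_k)=1$. Every word in \eqref{eq:list} occurs as $u_k$ for infinitely many $k$. Hence $\chi$ kills $t_1at_1^{-1}$ and $t_1bt_1^{-1}$, which generate $N$. Thus $N$ has no nontrivial finite quotient.

Since $N$ is finitely generated, it is perfect. By Malcev's theorem that finitely generated linear groups are residually finite, it has no nontrivial finite-dimensional representation. Finally, $N\ne1$ because $\Z^3$ has no two-dimensional classifying space. A nontrivial group without nontrivial finite quotients is infinite.
\end{proof}

\subsection{Equidistribution}

The labels of closed paths in $X'_j$ are trivial in $N$. Reading labels along paths from a base vertex therefore defines maps $f_j:V_j\to N$ with
\begin{equation}\label{eq:fj}
f_j(v)^{-1}f_j(w)=\ell(e)\qquad\text{for every edge $e$ from $v$ to $w$}.
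\end{equation}
This is an expander in $N$, where $\Sigma$ is the finite set of possible labels $\ell(e)$. We regard the measures \eqref{eq:mj} and \eqref{eq:nu} as elements of $C^*(N)$.

The following proposition is the property of $N$ on which everything rests. Its proof uses the idea of Gromov and Silberman \cite{gromov,silberman} that a walk on a randomly labelled expander imitates a random walk on the group.

\begin{prop}[Equidistribution]\label{prop:equi}
The sequence $(m_j)_j$ converges in the norm of $C^*(N)$. Its limit $p$ acts in every unitary representation as the projection onto the invariant vectors. In particular, $N$ has property~\textup{(T)}.
\end{prop}

\begin{proof}
\emph{1. Approximation by short paths.}
Put $\varepsilon_L:=(L+1)5^{-L/2}$. This sequence decreases to zero. We claim that
\begin{equation}\label{eq:short}
\|\nu_{j,L}-m_j\|\le\varepsilon_L\qquad(\forall j,L).
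\end{equation}
Let $R_{j,L}(v,w)$ be the probability that a uniformly chosen path of length $L$ from $v$ ends at $w$. The operator $R_{j,L}$ is a polynomial in the adjacency operator and fixes the constants. By the usual recursion for non-backtracking paths, it acts on an adjacency eigenvector with eigenvalue $2\sqrt5\cos\theta$ by the scalar
\[
5^{-L/2}\,\frac{5\sin((L+1)\theta)-\sin((L-1)\theta)}{6\sin\theta}.
\]
Hence $\|R_{j,L}-e_j\|\le\varepsilon_L$, where $e_j$ is the projection onto the constants. The column $W_j:=|V_j|^{-1/2}(f_j(v))_{v\in V_j}$ is an isometry over $C^*(N)$. By \eqref{eq:fj},
\[
\nu_{j,L}-m_j=W_j^*\bigl(1\otimes(R_{j,L}-e_j)\bigr)W_j.
\]
This proves \eqref{eq:short}.

\emph{2. Averaging over one colour.}
Fix $g$ in $N$. We claim that there is a constant $C_g$ such that
\begin{equation}\label{eq:onestep}
\|(g-1)T(e)\xi\|^2\le C_g\bigl(\|\xi\|^2-\|T(e)\xi\|^2\bigr)
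\end{equation}
for every oriented edge $e$ and every vector $\xi$ in any unitary representation of $N$.

There are only finitely many elements $T=T(e)$. Each has the form $\frac13(h_0+h_1+h_2)$, where the pair $(h_1h_0^{-1},h_2h_0^{-1})$ is conjugate in $N$ to $(a,b)$ or to $(a^{-1},b^{-1})$. In particular, this pair generates $N$. Put
\[
\delta^2:=\|\xi\|^2-\|T\xi\|^2=\frac13\sum_{i=0}^2\|h_i\xi-T\xi\|^2.
\]
Then
\[
\|h_ih_0^{-1}T\xi-T\xi\|\le\|T\xi-h_0\xi\|+\|h_i\xi-T\xi\|\le2\sqrt3\,\delta.
\]
Writing $g$ as a word in the generating pair gives \eqref{eq:onestep}.

\emph{3. Asymptotic invariance.}
Let $\eta$ be a unit vector in a unitary representation, and fix $j$. Put $\alpha_0:=1$ and
\[
\alpha_L:=\avg\ \|T(e_1)\cdots T(e_L)\eta\|^2,
\]
where the average is over the paths of length $L$ in $X_j$. Since the graph is regular, deleting the first edge of a uniformly chosen path gives a uniformly chosen path of length $L-1$. Convexity and \eqref{eq:onestep} imply
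\[
\|(g-1)\bar\nu_{j,L}\,\eta\|^2\le C_g(\alpha_{L-1}-\alpha_L).
\]
The right-hand sides sum to at most $C_g$. By the Cauchy--Schwarz inequality, for every $K\ge1$ we obtain
\[
\Bigl\|(g-1)\frac1K\sum_{L=K+1}^{2K}\bar\nu_{j,L}\Bigr\|\le\sqrt{C_g/K}
\]
in $C^*(N)$. Lemma~\ref{lem:colouring} and \eqref{eq:short} now give
\[
\limsup_{j\to\infty}\|(g-1)m_j\|\le\sqrt{C_g/K}+2\varepsilon_K.
\]
Since $K$ is arbitrary,
\begin{equation}\label{eq:invariance}
\lim_{j\to\infty}\|(g-1)m_j\|=0\qquad(\forall g\in N).
\end{equation}

\emph{4. Convergence.}
Given $\varepsilon>0$, choose $L$ with $\varepsilon_L<\varepsilon$. All $\nu_{i,L}$ are probability measures on the finite set $\Sigma^L$. By \eqref{eq:invariance}, for all large $j$ we have $\|\nu_{i,L}m_j-m_j\|<\varepsilon$ for every $i$. By \eqref{eq:short}, then $\|m_im_j-m_j\|<2\varepsilon$.

If $i$ is also large, exchanging $i$ and $j$ and taking adjoints gives $\|m_im_j-m_i\|<2\varepsilon$. Thus $(m_j)_j$ is a Cauchy sequence. Its limit $p$ is self-adjoint and fixes every invariant vector. By \eqref{eq:invariance}, its range consists of invariant vectors.
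\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We take the group $N$ of Definition~\ref{def:G} and apply Lemma~\ref{lem:vanishing} with
\[
A:=C^*(N)\otimes_{\max}B,\qquad u_g:=g\otimes1,\qquad\rho(b):=(1-p)\otimes b.
\]
It suffices to verify \eqref{eq:mixing} for every state $\phi$ on $A$.

Let $\pi$ be the representation of $N$ on the range of $(1-p)\otimes1$ in the GNS space of $\phi$. For $b$ in $B$ there are vectors $\xi,\eta$ in this range with $\phi(\rho(b)u_g)=\langle\pi(g)\xi,\eta\rangle$ for all $g$. By Proposition~\ref{prop:equi},
\[
\sum_gm_j(g)|\phi(\rho(b)u_g)|^2
=\bigl\langle(\pi\otimes\bar\pi)(m_j)(\xi\otimes\bar\xi),\eta\otimes\bar\eta\bigr\rangle
\longrightarrow
\bigl\langle(\pi\otimes\bar\pi)(p)(\xi\otimes\bar\xi),\eta\otimes\bar\eta\bigr\rangle.
\]
The representation $\pi$ has no nonzero invariant vector. By Proposition~\ref{prop:G}(3), it has no nonzero finite-dimensional subrepresentation. It therefore commutes with no nonzero Hilbert--Schmidt operator, which means that $(\pi\otimes\bar\pi)(p)=0$.
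\end{proof}

\begin{rem}
For $B=D=\C$ the mechanism can be seen directly. Let $\pi$ be a graded representation of $N$ without nonzero invariant vectors. Let $\mathsf F$ be an odd self-adjoint operator such that $\mathsf F^2-1$ and all $[\mathsf F,\pi(g)]$ are compact. Put $\mathsf F_v:=\pi(f_j(v))\,\mathsf F\,\pi(f_j(v))^*$ and $\bar{\mathsf F}_j:=\avg_v\mathsf F_v$. The spectral gap of $X_j$ gives the operator inequality
\[
0\le\avg_v\mathsf F_v^2-\bar{\mathsf F}_j^2\le\frac1{2(1-\lambda)}\avg_{v\sim w}(\mathsf F_v-\mathsf F_w)^2.
\]
By equidistribution, the averages of the conjugates of any compact operator by the $\pi(f_j(v))$ tend to zero in norm. Hence the right-hand side tends to $0$, and $\avg_v\mathsf F_v^2$ tends to $1$. For large $j$, the operator $\bar{\mathsf F}_j$ is thus an invertible compact perturbation of $\mathsf F$, and the index vanishes.\fin
\end{rem}

\section{An invisible class}\label{sec:class}

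Throughout this section, $G$, $N$ and $\varphi$ are as in Proposition~\ref{prop:G}. Group homology has integer coefficients and is computed by the normalized bar complex.

\subsection{Transgression}

Write $\varphi_1,\varphi_2,\varphi_3$ for the coordinates of $\varphi$. The $3$-cocycle
\[
\mathrm{vol}(g,h,k):=\varphi_1(g)\varphi_2(h)\varphi_3(k)
\]
on $G$ represents the pullback of a generator of $H^3(\Z^3;\Z)$.

\begin{lem}\label{lem:transgression}\mbox{}
\begin{enumerate}
\item There is a computable normalized cochain $\beta:G\times G\to\Z$ with $d\beta=\mathrm{vol}$.
\item The restriction $\beta|_N$ is a cocycle. There is a class $z$ in $H_2(N)$ which maps to zero in $H_2(G)$ and satisfies $\langle\beta|_N,z\rangle=1$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{1.} Let $\mathcal B_*$ be the normalized bar resolution of $\Z$ over $\Z G$. Let $\mathcal C_*$ be the free resolution of length two given by the recursive aspherical presentation of $G$. Choose chain maps $\sigma:\mathcal B_*\to\mathcal C_*$ and $\tau:\mathcal C_*\to\mathcal B_*$ over the identity of $\Z$, and a homotopy $h$ with $\id-\tau\sigma=\partial h+h\partial$.

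In the usual inductive construction, the value of each of these maps on a basis element is a preimage, under the differential, of an element already computed. The word problem in $G$ is solvable, so such a preimage can be found by exhaustive search. The maps can therefore be chosen computable.

Since $\mathcal C_3=0$, we have $\id=\partial h+h\partial$ on $\mathcal B_3$. Thus $\mathrm{vol}=\mathrm{vol}\circ h\circ\partial$, and we put $\beta:=\mathrm{vol}\circ h$.

\emph{2.} The cocycle $\mathrm{vol}$ vanishes on $N$, so $\beta|_N$ is a cocycle. Since $N$ is perfect, the differential
\[
d^2:H_3(\Z^3)\longrightarrow H_1(\Z^3;H_1(N))
\]
of the Lyndon--Hochschild--Serre spectral sequence is zero. Every class in $H_3(\Z^3)$ is therefore transgressive, that is, $\varphi_*:H_3(G,N)\to H_3(\Z^3)$ is surjective.

Choose a $3$-chain $c$ of $G$ with $\mathrm{vol}(c)=1$ whose boundary is a chain of $N$. The class $z:=[\partial c]$ dies in $H_2(G)$, and $\beta(\partial c)=\mathrm{vol}(c)=1$.
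\end{proof}

For connected two-dimensional CW complexes $Y$ there is a natural decomposition $K_0(Y)\cong\Z\oplus H_2(Y)$. Let $y_N$ in $K_0(BN)$ correspond to $(0,z)$, and put
\[
\zeta:=\mu_N(y_N)\in K_0(C^*(N)).
\]
Since $BG$ is also two-dimensional, $y_N$ maps to zero in $K_0(BG)$. Naturality of assembly gives
\begin{equation}\label{eq:dies}
\zeta\longmapsto0\quad\text{under }K_0(C^*(N))\longrightarrow K_0(C^*(G)).
\end{equation}

\subsection{The fibre product}

We consider the group
\[
\Lambda:=\{(g,g')\in G\times G\mid\varphi(g)=\varphi(g')\}.
\]
Fibre products of Rips extensions are familiar from the solution of Grothendieck's problem on profinite completions \cite{bridson-grunewald}. The group $\Lambda$ is generated by $(a,1)$, $(b,1)$ and the diagonal copy of $G$, so it is finitely generated. As a subgroup of $G\times G$, it has solvable word problem and a four-dimensional classifying space.

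The two projections $\pr_1,\pr_2:\Lambda\to G$ pull $\mathrm{vol}$ back to the same cocycle. Hence
\begin{equation}\label{eq:omega}
\omega:=\pr_2^*\beta-\pr_1^*\beta
\end{equation}
is a computable integral $2$-cocycle on $\Lambda$. Let $\mathcal L_\Lambda$ be a line bundle on $B\Lambda$ with first Chern class $[\omega]$. Let $y_\Lambda$ in $K_0(B\Lambda)$ be the image of $y_N$ under the inclusion $g\mapsto(1,g)$.

\begin{prop}\label{prop:Lambda}
We have $\langle[\mathcal L_\Lambda],y_\Lambda\rangle=1$, and $y_\Lambda$ is invisible.
\end{prop}

\begin{proof}
Since $\beta$ is normalized, $\omega$ restricts to $\beta|_N$ on $1\times N$. As $\ch(y_N)=z$, the pairing equals $\langle\beta|_N,z\rangle=1$.

The inclusion $N\times N\subseteq\Lambda$ induces a homomorphism
\[
\iota:C^*(N)\otimes_{\max}C^*(N)\longrightarrow C^*(\Lambda).
\]
Naturality of assembly gives
\begin{equation}\label{eq:split}
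\mu_\Lambda(y_\Lambda)=\iota_*([1]\otimes\zeta)
=\iota_*([p]\otimes\zeta)+\iota_*([1-p]\otimes\zeta).
\end{equation}

We show that the first summand is zero. The subgroup $N\times1$ is normal in $\Lambda$, so its Kazhdan projection $p_1:=\iota(p\otimes1)$ is central in $C^*(\Lambda)$. This subgroup is the kernel of the surjection $\pr_2$, and its elements act trivially on $p_1$. Multiplication by $p_1$ therefore factors as
\[
C^*(\Lambda)\xrightarrow{\pr_2}C^*(G)\longrightarrow p_1C^*(\Lambda).
\]
Consequently, the homomorphism $b\mapsto\iota(p\otimes b)=p_1\,\iota(1\otimes b)$ factors through the map $C^*(N)\to C^*(G)$ induced by the inclusion. By \eqref{eq:dies}, it sends $\zeta$ to zero.

Now let $D$ be separable and exact, and let $x$ be in $KK_0(C^*(\Lambda),D)$. Theorem~\ref{thm:B}, applied with $B=C^*(N)$ to the class $\iota^*(x)$, shows that $x_*$ kills the second summand of \eqref{eq:split}.
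\end{proof}

\subsection{Passage to a finitely presented group}\label{sec:fp}

Group homomorphisms send invisible classes to invisible classes. It remains to map $\Lambda$ to a finitely presented group to which the class $[\omega]$ extends. We use the following refinement of Higman's embedding theorem.

\begin{theorem}[Ould Houcine \cite{ould-houcine}]\label{thm:centre}
Every finitely generated recursively presented group embeds in a finitely presented group with the same centre.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Proposition~\ref{prop:Lambda} proves the last assertion. Let
\[
0\longrightarrow\Z\longrightarrow\widehat\Lambda\longrightarrow\Lambda\longrightarrow1
\]
be the central extension defined by $\omega$. The group $\widehat\Lambda$ is finitely generated. Since $\omega$ is computable and $\Lambda$ has solvable word problem, $\widehat\Lambda$ has solvable word problem and is recursively presented.

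By Theorem~\ref{thm:centre}, it embeds in a finitely presented group $\widehat\Gamma$ in which $\Z$ remains central. The quotient $\Gamma:=\widehat\Gamma/\Z$ is finitely presented and contains $\Lambda$. The class in $H^2(\Gamma;\Z)$ of the extension $\widehat\Gamma\to\Gamma$ restricts to $[\omega]$. Let $\mathcal L$ be a line bundle with this first Chern class, and let $y$ be the image of $y_\Lambda$ in $K_0(B\Gamma)$. Proposition~\ref{prop:Lambda} gives both asserted properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
Represent $z$ by a map from a closed connected oriented surface $Y$ to $BN$, and choose a spin structure on $Y$. Its Dirac operator has index zero, so it represents $y_N$.

Put $\pi:=\Gamma\times\Z^{n-2}$ and consider $Y\times\mathbb T^{n-2}\to B\pi$. Since $n\ge4$ and $\pi$ is finitely presented, finitely many spin surgeries on embedded $0$-spheres and circles produce a map $M\to B\pi$ which is an isomorphism on fundamental groups. By bordism invariance, the Dirac class of $M$ is $y\times[\mathbb T^{n-2}]$. Its Chern character is the image of the fundamental class of $M$, and it pairs to $1$ with the product of $c_1(\mathcal L)$ and the orientation class of the torus. Together with the theorem of Hanke and Schick, this proves the first assertion.

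The assembly image of the Dirac class is $\mu_\Gamma(y)\otimes\theta$ for a class $\theta$ in $K_n(C^*(\Z^{n-2}))$. For $x$ in $KK_0(C^*(\pi),D)$, the Kasparov product of $\theta$ and $x$ over $C^*(\Z^{n-2})$ is a Kasparov class from $C^*(\Gamma)$ to a suspension of $D$. If $D$ is exact, this class kills $\mu_\Gamma(y)$. This proves the second assertion.
\end{proof}

\section{Relations with other work and further questions}\label{sec:relations}

\subsection{Counterexamples to the Baum--Connes conjecture}

Higson, Lafforgue and Skandalis \cite{hls} use the ghost projection of an expander to show that a sequence of reduced algebras is not exact on $K$-theory. Lemma~\ref{lem:vanishing} uses the same projection, and transports it along a Kasparov class to an algebra for which the sequence is exact. For the relation between $\gamma$-elements and coarse geometry, see Emerson and Meyer \cite{emerson-meyer}.

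A recent preprint of OpenAI \cite{openai}, for which we rely on the account in \cite[Section~9.4.2]{xie}, gives a finitely generated torsion-free group with a rational class of degree two that dies under \emph{reduced} assembly. Such a group has no $\gamma$-element, and its class pairs trivially with the $K$-homology of the reduced algebra. That statement leaves the $K$-homology of the maximal algebra uncontrolled, and the latter is the source of \eqref{eq:coassembly}. We do not use that result.

\subsection{$E$-theory and quasi-representations}

Bunke \cite{bunke} considers coassembly on $E$-theory, through which \eqref{eq:coassembly} factors:
\[
KK_0(C^*(\Gamma),\C)\longrightarrow E_0(C^*(\Gamma),\C)\longrightarrow K^0(B\Gamma).
\]
Our argument does not apply to the second map. It needs the maps \eqref{eq:xC} for the non-exact algebras $\bM$ and $\bM/\bI$, and an $E$-theory class does not supply them.

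The obstruction also cannot be seen at a finite stage of the presentation of $G$. Keeping finitely many components of $\Omega$ gives hyperbolic groups $G_k$ \cite{gruber}, and $\Lambda$ is the colimit of the groups $G_k\times_{\Z^3}G_k$. These embed coarsely in a Hilbert space, so no lift of $y_\Lambda$ to one of them is invisible. The proof therefore gives no obstruction to the almost flat bundles of Connes, Gromov and Moscovici \cite{cgm}, which involve only finitely many relations at a time.

\begin{prob}
Is there a finitely presented group $\Gamma$ with a class in $K_0(B\Gamma)$ which pairs nontrivially with $K^0(B\Gamma)$ and trivially with $E_0(C^*(\Gamma),\C)$?\fin
\end{prob}

\subsection{Finite classifying spaces}

Theorem~\ref{thm:centre} gives no control of $B\Gamma$ above dimension two. Sapir's embedding theorem \cite{sapir} produces finite classifying spaces, but it applies to groups with aspherical presentations. The group $\Lambda$ has none, since it contains $N\times N$ and $z\times z\ne0$ in $H_4(N\times N)$.

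\begin{prob}
Is there a closed aspherical spin manifold whose Dirac class is invisible?\fin
\end{prob}

\end{document}
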